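\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On the failure of soliton resolution\\ for the 2d Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that soliton resolution fails for the Zakharov system in two space dimensions, and that the failure is stable under radial perturbations. For every sufficiently large mass there is an open set of radial data, containing smooth compactly supported ones, whose solutions are global and bounded in the energy space but keep almost all of their mass forever in a ring expanding at the speed of sound. Up to arbitrarily small errors in the exponents, the ring has width $t^{1/3}$ and height $t^{-2/3}$. It is confined by the sound wave which it generates, and it is neither a solitary wave nor radiation. Rings of arbitrarily small mass occur as well if the wave datum is only required to have finite energy. Hence, in contrast to dimensions three and four, scattering below the ground state is false in the radial energy space, even for small data.

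\medskip
\noindent AMS classification: 35Q55, 35B40
\end{abstract}

\section{Introduction and main result}\label{sect:intro}

This paper concerns the long time behaviour of the Zakharov system in the plane,
\begin{equation}\label{eq:zs}
 i\partial_t u+\Delta u=nu,\qquad \partial_t^2 n-\Delta n=\Delta|u|^2,
\end{equation}
with radial initial data $(u,n,\partial_tn)|_{t=0}=(u_0,n_0,n_1)$. Here the complex function $u$ is the envelope of the Langmuir oscillations of a plasma, and the real function $n$ is an ion sound wave of speed one \cite{Z}.

The soliton resolution conjecture (see \cite{Tao}) predicts that a generic bounded global solution of a dispersive equation splits into solitary waves and radiation. We show that \eqref{eq:zs} has a third kind of asymptotic state. Let $\mathbf E$ be the energy space of radial data in $H^1\times L^2\times\dot H^{-1}$, and let
\[
 \mathbf H:=\big\{(u_0,n_0,n_1)\in\mathbf E:\ n_0\in\dot H^{-1/2},\ n_1\in\dot H^{-3/2}\big\}
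\]
with the natural norm. This space contains all radial Schwartz data of finite energy. Our main result is the following.

\begin{theorem}\label{main}
For every $\eps\in(0,10^{-2})$ there is $M_0$ such that for each $M\ge M_0$ there is an open set $\mathcal U\subset\mathbf H$ with the following properties. It contains a smooth compactly supported datum with $\|u_0\|_{L^2}^2=M$. Every solution with data in $\mathcal U$ exists for all $t\ge0$ and is bounded in $\mathbf E$. For all large $t$ there are real numbers $\theta(t),\lambda(t),r_0(t)$ such that
\begin{equation}\label{eq:ring}
 \Big\|u(t)-e^{i\theta+i|x|/2}\Big(\frac{M\lambda}{4\pi t}\Big)^{1/2}\sech\big(\lambda(|x|-r_0)\big)\Big\|_{L^2}\le\eps\sqrt M
\end{equation}
and
\[
 t^{-\frac13-\eps}\le\lambda(t)\le t^{-\frac13+\eps},\qquad |r_0(t)-t|\le t^{\frac13+\eps}.
\]
Moreover,
\begin{equation}\label{eq:trapped}
 \liminf_{t\to\infty}\int_{||x|-t|\le t^{2/5}}|u(t,x)|^2\,dx\ge(1-\eps)\|u_0\|_{L^2}^2 .
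\end{equation}
\end{theorem}

Property \eqref{eq:trapped} is incompatible with a resolution into solitons and radiation, even in a very weak sense.

\begin{corollary}\label{cor}
Let $u$ be a radial solution satisfying \eqref{eq:trapped}. Let $t_k\to\infty$ and $\varphi_1,\dots,\varphi_J\in L^2(\R^2)$, and let $f_{j,k}$ be any functions with
$|f_{j,k}(x)|\le\ell_{j,k}^{-1}|\varphi_j((x-x_{j,k})/\ell_{j,k})|$ for some $\ell_{j,k}>0$ and $x_{j,k}\in\R^2$. Then
\[
 \liminf_{k\to\infty}\Big\|u(t_k)-\sum_{j=1}^Jf_{j,k}\Big\|_{L^2}^2\ge(1-\eps)\|u_0\|_{L^2}^2 .
\]
\end{corollary}

\begin{remark}
The $f_{j,k}$ may be standing or travelling waves, concentrating or spreading bubbles, or the asymptotic form $t^{-1}e^{i|x|^2/4t}\varphi(x/t)$ of a free wave with an arbitrary phase correction. None of these accounts for any part of the mass in the ring.
\end{remark}

\begin{remark}
The stability in Theorem \ref{main} is with respect to radial perturbations, and we make no claim about non-radial ones. We also do not determine the least mass for which data in $\mathbf H$ can produce a ring.
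\end{remark}

The local theory of \eqref{eq:zs} is well understood. Well-posedness in the energy space is due to Bourgain--Colliander \cite{BC} and Ginibre--Tsutsumi--Velo \cite{GTV}, and Bejenaru--Herr--Holmer--Tataru \cite{BHHT} reached the space $L^2\times H^{-1/2}\times H^{-3/2}$. Finite energy solutions are global if $\|u_0\|_{L^2}\le\|Q\|_{L^2}$, where $Q$ is the ground state of the focusing cubic Schr\"odinger equation, and Glangetas--Merle \cite{GM} constructed blow-up solutions above this mass. For recent progress on blow-up see \cite{GLM,Liu}.

Much less is known about the behaviour of global solutions. In dimension three, small solutions scatter if they are radial \cite{GN} or localized \cite{HPS}, and the radial dynamics is classified below and slightly above the ground state energy \cite{GNW,GN2}. In dimension four, Candy--Nakanishi \cite{CN} proved scattering below the ground state; they list even small data scattering in dimension two as an open problem. In the plane there are constructions of wave operators \cite{GV} and of travelling waves \cite{R}.

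A guiding principle in \cite{BHHT} is that \eqref{eq:zs} formally reduces to the cubic Schr\"odinger equation as the sound speed tends to infinity. For that equation all solutions with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ scatter \cite{KTV,D}. It is natural to ask whether the same holds for radial finite energy solutions of \eqref{eq:zs}, for which travelling waves are no obstruction. The answer is negative.

\begin{theorem}\label{thm:small}
For every $\eps>0$ there is a smooth datum with $\|(u_0,n_0,n_1)\|_{\mathbf E}\le\eps$ and $0\ne u_0\in C_c^\infty$ whose solution is global and satisfies \eqref{eq:trapped}. The same is true after any sufficiently small perturbation of the datum in $\mathbf H$.
\end{theorem}

In Theorem \ref{thm:small} the ring is held by a slowly decaying tail of the wave datum, which does not belong to $\dot H^{-1/2}$. Whether data in $\mathbf H$ below the ground state mass scatter is not decided here. In Theorem \ref{main} no tail is present, and the ring creates its own potential well.

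Let us describe the mechanism. Schr\"odinger waves of radial frequency $\frac12$ move at the speed of sound. Near the sound cone we write $u\approx|x|^{-1/2}e^{i(|x|/2-t/4)}w(t,y)$ and $n\approx-\partial_yq(t,y)$, where $y=|x|-t$. This leads to a cylindrical version of the Yajima--Oikawa system \cite{YO},
\begin{equation}\label{eq:model}
 i\partial_tw=Lw,\quad L=-\partial_y^2-(\partial_yq),\qquad \partial_tq=\frac{|w|^2-q}{2t}.
\end{equation}
The potential changes on the time scale $t$. If $L$ has a ground state $\psi$ of width $\ll\sqrt t$, then $w$ can follow it adiabatically. The forcing by $\psi^2$ leaves the spectrum of $L$ unchanged and moves the well inwards, so that only the geometric term $-q/2t$ makes the well shallower. For large mass the inward motion is fast, and it keeps restoring the $\sech^2$ shape of the well. For this shape the width grows like $t^{1/3}\ll\sqrt t$, and the picture is consistent for all time.

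The main difficulty is that the radiation is merely small in $L^2$ and bounded in the energy space. We prove no dispersive decay for it. Instead, the proof rests on
\begin{enumerate}
\item an exact quartic identity, which shows that the radiation cannot drain the bound state;
\item a trace estimate, which shows that the radiation cannot build a competing well;
\item an explicit formula for the isospectral flow.
\end{enumerate}
Here (1) is an adiabatic theorem in the spirit of Kato \cite{K}, and the identity is a polarized relative of the bilinear virial identities of Planchon--Vega \cite{PV}. The formula in (3) is the classical double commutation formula, see \cite{PT}.

Ring solitons followed by a wake are familiar in the physics literature on the cylindrical KdV equation, see \cite{M}. Non-scattering global solutions beyond solitons were constructed for the energy critical wave equation by Donninger--Krieger \cite{DK}, and stable self-similar states for certain Schr\"odinger type equations in dimension at least five are described by Soffer \cite{S}. Those states are centred at the origin and arise by different mechanisms.

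Section \ref{sect:not} fixes the notation and states two one-dimensional lemmas, whose proofs are in the Appendix. In Section \ref{sect:reduced} we derive \eqref{eq:model} with error bounds. Section \ref{sect:adiabatic} contains the adiabatic estimates, which are the core of the paper. Theorem \ref{main} is proved in Section \ref{sect:proof}, and Theorem \ref{thm:small} and Corollary \ref{cor} in Section \ref{sect:counter}.

\section{Notation and function spaces}\label{sect:not}

The symbols $\ls$, $\gs$ and $\sim$ have their usual meaning. We fix
\[
 \eta=10^{-3},\qquad \alpha=\tfrac12-\eta,
\]
and an even function $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We write $r=|x|$, $\omega=x/r$ and $y=r-t$, and regard radial functions also as functions of $(t,y)$. A prime denotes $\partial_y=\partial_r$. A dot denotes the time derivative at fixed $y$, that is, $\partial_t+\partial_r$. Norms of functions of $y$ refer to the measure $dy$. We put $Z_k=Z_k(t)=\{|y|\le k\sqrt t\}$.

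For $\lambda>0$ let $\|f\|_{H^1_\lambda}^2=\|f\|_{L^2}^2+\lambda^{-2}\|f'\|_{L^2}^2$ on $\R$, and let $H^{-1}_\lambda$ be the dual space. For an interval $J$, the space $H_\lambda^{-1}(J)$ is defined with test functions supported in $J$. We have
\begin{equation}\label{eq:emb}
 \|f\|_{L^\infty}\ls\lambda^{\frac12}\|f\|_{H^1_\lambda},\qquad
 \|f_0+f_1+f_2'\|_{H^{-1}_\lambda}\ls\|f_0\|_{L^2}+\lambda^{\frac12}\|f_1\|_{L^1}+\lambda\|f_2\|_{L^2}.
\end{equation}
Potentials are measured through the oscillation of their primitives,
\[
 [q]_\lambda:=\lambda^{-1}\sup_{|y_1-y_2|\le1/\lambda}|q(y_1)-q(y_2)|.
\]
A partition of unity at scale $1/\lambda$ and an integration by parts give
\begin{equation}\label{eq:mult}
 \|q'f\|_{H^{-1}_\lambda}\ls\min\big\{\lambda^2[q]_\lambda,\ \lambda^{\frac32}\|q\|_{L^2}\big\}\|f\|_{H^1_\lambda},
\end{equation}
and also $|\int q'|f|^2|\ls[q]_1\|f\|_{L^2}\|f\|_{H^1}$. Hence, for real $q$ with $[q]_1<\infty$, the operator
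\[
 L_q:=-\partial_y^2-q'
\]
is self-adjoint and bounded below, with form domain $H^1$. We use two reference profiles,
\[
 P_*(y)=2(1+\tanh y),\qquad P_\flat(y)=\sgn(y)|y|^\alpha,
\]
and write $P_{\lambda,y_0}(y)=\lambda P(\lambda(y-y_0))$. The operator $L_{P_*}=-\partial_y^2-2\sech^2y$ has the lowest eigenvalue $-1$, with eigenfunction $\psi_*=2^{-1/2}\sech y$, and $\|\psi_*'\|_{L^2}^2=\frac13$.

\begin{lemma}\label{lem:spec}
There are absolute constants $\delta_0,\gamma>0$ with the following property. Let $P\in\{P_*,P_\flat\}$, and let $q$ be real and continuous with $[q-P_{\lambda,y_0}]_\lambda\le\delta_0$. Then the bottom of the spectrum of $L_q$ is a simple eigenvalue $E\sim-\lambda^2$, with a normalized eigenfunction $\psi>0$, and
\begin{equation}\label{eq:decay}
 \psi(y)+\lambda^{-1}|\psi'(y)|\ls\lambda^{\frac12}e^{-\gamma\lambda|y-y_0|}.
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\psi$ and $R=(L_q-E)^{-1}(1-\Pi)$. The objects
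\[
 \lambda^{-2}E\in\R,\qquad\psi\in H^1_\lambda,\qquad\Pi,\ \lambda^2R:\ H^{-1}_\lambda\to H^1_\lambda
\]
are bounded, and they are smooth and Lipschitz functions of $\lambda^{-2}L_q:H^1_\lambda\to H^{-1}_\lambda$. All implicit constants are absolute.
\end{lemma}

\begin{lemma}\label{lem:ode}
Let $J$ be the interval of length $2/\Lambda$ centred at $y$, and let $q\in C^1(J)$ be real with oscillation at most $K\Lambda$. If $h''+q'h+\tau h=f$ on $J$ for some $\tau\in\R$, then
\[
 |h(y)|^2\le C_K\Lambda\big(\|h\|_{L^2(J)}^2+\Lambda^{-4}\|f\|_{H^{-1}_\Lambda(J)}^2\big),
\]
where $C_K$ does not depend on $\tau$.
\end{lemma}

\section{The reduced system}\label{sect:reduced}

We use the following facts from \cite{BC,GTV}. The system \eqref{eq:zs} is locally well-posed in $H^1\times L^2\times H^{-1}$, with an existence time depending only on the norm of the data. Higher regularity and radial symmetry persist. For data in $\mathbf E$ we may write $\partial_tn=-\nabla\cdot(v\omega)$ with radial $v\in L^2$, so that
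\begin{equation}\label{eq:nv}
 \partial_tn+\partial_rv+v/r=0,\qquad\partial_tv+\partial_r(n+|u|^2)=0,
\end{equation}
and the mass and the energy
\[
 m:=\frac1{2\pi}\|u\|_{L^2}^2,\qquad H:=\int_{\R^2}|\nabla u|^2+\tfrac12n^2+\tfrac12v^2+n|u|^2\,dx
\]
are conserved.

It is convenient to prescribe the data at a large time $T$. We split $(n,v)=(n^\flat,v^\flat)+(n^\sharp,v^\sharp)$. Here $(n^\flat,v^\flat)$ is a fixed radial free wave in $H^\infty$ such that
\begin{equation}\label{eq:tail}
 n^\flat=-t^{-\frac12}\Phi'(y)+O(t^{-1-\eta})\quad\text{in }Z_6,
\end{equation}
where $\Phi$ is smooth, $\Phi'$ is bounded and $|\Phi(y)|\ls(1+|y|)^{1/2}$. For Theorem \ref{main} we take $n^\flat=0$ and $\Phi=0$. The remaining part is written as $n^\sharp=-\nabla\cdot(g\omega)$, $v^\sharp=\partial_r\phi$, where the radial functions $g,\phi$ solve
\begin{equation}\label{eq:gphi}
 \partial_t(g\omega)=\nabla\phi,\qquad\partial_t\phi=\nabla\cdot(g\omega)-|u|^2.
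\end{equation}
The free flow of \eqref{eq:gphi} is unitary on $L^2$, commutes with derivatives and convolutions, and has propagation speed one.

\begin{definition}\label{def:adm}
Fix $K\ge1$ and $P_0\in C_c^\infty(\R)$, and put $a_0(y)=T^{-1/3}P_0(T^{1/3}y)$. A radial solution on $[T,T^*]$ with $u,g\omega,\phi\in H^\infty$ is \emph{admissible} if
\begin{enumerate}
\item its datum at time $T$ has norm at most $K$ in $\mathbf E$;
\item at time $T$ we have $(g,\phi)=(a_0,-a_0)+(g_1,\phi_1)$ with $\|(g_1\omega,\phi_1)\|_{\dot H^{1/2}\cap\dot H^1}\le1$;
\item $\int_{|x|\le2}|u(t)|^2dx\le c_0$ on $[T,T^*]$, where $c_0>0$ is a small absolute constant.
\end{enumerate}
\end{definition}

Note that the norm in (2) is equivalent to the $\mathbf H$-norm of the corresponding wave datum. In this section and the next, the solution is admissible and $T$ is large. Implicit constants may depend on $K$, $P_0$ and $n^\flat$, but not on $T$ or $T^*$. Time integrals are always restricted to $[T,T^*]$.

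The Gagliardo--Nirenberg inequality near the origin and the radial Sobolev inequality
\begin{equation}\label{eq:strauss}
 r^{\frac12}|h|\ls\|h\|_{L^2(\R^2)}^{1/2}\|\nabla h\|_{L^2(\R^2)}^{1/2}\qquad(|h|\text{ radial})
\end{equation}
give $\|u\|_{L^4}^4\le Cc_0\|u\|_{H^1}^2+C\|u\|_{L^2}^3\|\nabla u\|_{L^2}$ with an absolute constant $C$. Since $|\int n|u|^2|\le\frac14\|n\|_{L^2}^2+\|u\|_{L^4}^4$, the conservation laws imply
\begin{equation}\label{eq:energy}
 \|u(t)\|_{H^1(\R^2)}+\|n(t)\|_{L^2(\R^2)}+\|v(t)\|_{L^2(\R^2)}\ls1.
\end{equation}

We introduce the unknowns
\[
 a=\frac{g-\phi}2,\qquad b=\frac{g+\phi}2,\qquad
 \tilde w=r^{\frac12}e^{-i(r/2-t/4)}u,\qquad w=e^{-ib/2}\tilde w,\qquad\varrho=|w|^2 .
\]
Then $\int\varrho\,dy=m$, $n^\sharp=-a'-b'-g/r$, and
\begin{equation}\label{eq:exact}
 i\dot{\tilde w}+\tilde w''=\Big(n-\frac1{4r^2}\Big)\tilde w,\qquad
 \dot a=\frac{\varrho-a-b}{2r},\qquad
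 \dot b=2b'+\frac{g-\varrho}{2r}.
\end{equation}
Thus $a$ is the outgoing and $b$ the incoming part of the wave. The phase $e^{-ib/2}$ will remove $b'$ from the potential. The errors are controlled by the local energy
\[
 d(t):=\|w'\|_{L^2(Z_6)}+t^{\frac12}\|b'\|_{L^2(Z_6)}+t^{-\frac14}.
\]

\begin{lemma}[Pointwise bounds for the wave]\label{lem:wave}
We have $|g|+|\phi|\ls t^{-1/3}$ in $Z_6$, and $|b|\ls t^{-1/4}d(t)\log t$ in $Z_3$.
\end{lemma}

\begin{proof}
For $1\le\ell\le\sqrt t$ let $\chi_\ell$ be the multiple of $\chi(|x|/\ell)$ with integral one. We claim that
\begin{equation}\label{eq:moll}
 |\chi_\ell*(g\omega,\phi)|\ls\ell^{-1}+t^{-\frac12}\log t\quad\text{in }Z_6(t).
\end{equation}
The Bessel functions $J_0(z)$ and $J_1(z)$ are $O((1+z)^{-1/2})$. By the Fourier--Bessel representation and Cauchy--Schwarz, the free evolution of $(g_1,\phi_1)$ is therefore bounded by
\[
 \Big(\int_0^\infty\frac{dk}{(1+kr)(1+k)}\Big)^{\frac12}\ls r^{-\frac12}\log r\qquad(r\ge2).
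\]
Next, let $h$ be radial and supported in $r\ge r_1$. Any disc of radius $2\ell$ contains at most the fraction $C\ell/(\ell+r_1)$ of $\int|h|$. Interpolating between $L^1$ and $L^\infty$ we get
\[
 \|\chi_\ell*h\|_{L^2}+\ell\|\nabla\chi_\ell*h\|_{L^2}\ls(\ell(\ell+r_1))^{-\frac12}\|h\|_{L^1},
\]
and the same holds for $h\omega$. By \eqref{eq:strauss}, the free evolution of such mollified data is
\[
 O\big(t^{-\frac12}\ell^{-1}(1+r_1)^{-\frac12}\|h\|_{L^1}\big)\quad\text{in }Z_6(t).
\]
For $h=a_0$ we have $\|h\|_{L^1(\R^2)}\ls T$ and $r_1=T/2$, which gives $O(\ell^{-1})$. In Duhamel's formula, finite speed of propagation allows us to restrict the source $|u(s)|^2$ to $r\ge(s-8\sqrt t)_+$. Its contribution is thus at most
\[
 Ct^{-\frac12}\ell^{-1}\int_0^t\big(1+(s-8\sqrt t)_+\big)^{-\frac12}ds\ls\ell^{-1}.
\]
This proves \eqref{eq:moll}.

By \eqref{eq:energy}, $g$ and $\phi$ vary by $O((\ell/t)^{1/2})$ over distances $2\ell$ near $Z_6$, while $\omega$ varies by $O(\ell/t)$. The choice $\ell=t^{1/3}$ gives the first claim. With $\ell=\sqrt t$ we then obtain $|\chi_\ell*b|\ls t^{-1/2}\log t$ in $Z_3$. Since $|b-\chi_\ell*b|\ls t^{1/4}\|b'\|_{L^2(Z_6)}$ there, the second claim follows.
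\end{proof}

\begin{lemma}[Local energy decay]\label{lem:mor}
We have $d\ls1$, $\|w\|_{L^\infty(Z_6)}^2\ls d$, and
\begin{equation}\label{eq:mor}
 \int_t^{2t}d(s)^2\,ds\ls t^{\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
We have $2b'=v^\sharp-n^\sharp-g/r$ and $|w'|\le|\tilde w'|+|b'w|$. The first two claims follow from \eqref{eq:energy}, Lemma \ref{lem:wave} and the one-dimensional Sobolev inequality. From \eqref{eq:nv} and \eqref{eq:exact} we obtain the momentum law
\[
 \big(\Im(\bar{\tilde w}\tilde w')+rnv\big)^{\displaystyle\cdot}
 +\Big(2|\tilde w'|^2+\frac r2(n-v)^2+n\varrho-\frac12\varrho''\Big)'
 =\frac{n^2-v^2}2+\frac{n\varrho}r-\frac{\varrho}{2r^3}.
\]
Let $\zeta$ be smooth and non-decreasing, with $\zeta=0$ on $(-\infty,-10]$, $\zeta=1$ on $[10,\infty)$, and $\zeta'>0$ on $[-9,9]$. Multiply by $\zeta(y/\sqrt t)$, with $t$ fixed, and integrate over the times $s\in[t,2t]$. On the support of the weight $r\gs t$, so that
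\[
 \|(n,v)\|_{L^2(dy)}\ls t^{-\frac12},\qquad\|\varrho\|_{L^2(dy)}\ls1 .
\]
Hence the boundary terms, the right hand side, and the terms containing $n\varrho$ and $\varrho''$ each contribute $O(1)$. We conclude that
\[
 \int_t^{2t}\int_{|y|\le9\sqrt t}|\tilde w'|^2+r(n-v)^2\,dy\,ds\ls t^{\frac12}.
\]
The same argument with $u=0$ applies to $(n^\flat,v^\flat)$, and \eqref{eq:mor} follows.
\end{proof}

\begin{proposition}[Reduced system]\label{prop:red}
Put $p=a+t^{-1/2}\Phi$. In $Z_3$ we have
\begin{equation}\label{eq:red}
 i\dot w=-w''-p'w+F,\qquad\dot p=\frac{\varrho-p}{2t}+O\big(t^{-\frac54}d\log t\big).
\end{equation}
If $t^{-1/3-\eta}\ls\Lambda\ls t^{-1/3+\eta}$, then
\begin{equation}\label{eq:F}
 \|F\|_{H^{-1}_\Lambda(Z_3)}\ls\Lambda^{\frac12}t^{-\frac12}d^2+t^{-1-\eta}.
\end{equation}
\end{proposition}

\begin{proof}
The equation for $p$ follows from \eqref{eq:exact} and the last two lemmas, because $1/r-1/t=O(t^{-3/2})$. Next, \eqref{eq:exact} gives
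\[
 i\dot w=-\Big(\partial_y+\frac i2b'\Big)^2w+\Big(n^\flat-a'-\frac{3g+\varrho}{4r}-\frac1{4r^2}\Big)w.
\]
In view of \eqref{eq:tail} this is \eqref{eq:red} with
\[
 F=-\tfrac i2(b'w)'-\tfrac i2b'w'+\tfrac14(b')^2w+O(t^{-1}d+t^{-1-\eta})w .
\]
By \eqref{eq:emb}, the four terms have norms bounded by
\[
 \Lambda t^{-\frac12}d^{\frac32},\qquad\Lambda^{\frac12}t^{-\frac12}d^2,\qquad\Lambda^{\frac12}t^{-1}d^{\frac52},\qquad t^{-1}d+t^{-1-\eta}.
\]
Since $\Lambda\ls t^{-1/4}\le d\ls1$ and $\Lambda^{1/2}d\gs t^{-1/2}$, this proves \eqref{eq:F}.
\end{proof}

Finally, we pass to the whole line by setting
\[
 W=\chi(t^{-\frac38}y)\,w,\qquad q=t^{-\frac12}\Phi+\chi(\tfrac12t^{-\frac38}y)\,a,\qquad L=L_{q(t)} .
\]
Since $q=p$ on the support of $W$, we have
\begin{equation}\label{eq:line}
 i\dot W=LW+\mathcal F,\qquad\dot q=\frac{|W|^2-q}{2t}+e .
\end{equation}
Here $\mathcal F=\tilde\chi F+2(\tilde\chi'w)'-\tilde\chi''w+i\dot{\tilde\chi}w$, where $\tilde\chi=\chi(t^{-3/8}y)$. By \eqref{eq:red} and Lemmas \ref{lem:wave} and \ref{lem:mor},
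\begin{equation}\label{eq:e}
 \|e\|_{L^2}\ls t^{-1},\qquad|e|\ls t^{-\frac54}d\log t\quad\text{for }|y|\le t^{\frac38}.
\end{equation}

\section{Adiabatic estimates}\label{sect:adiabatic}

The aim of this section is the next theorem. We write $E(t),\psi(t),\Pi(t),R(t)$ for the objects associated with $L$ by Lemma \ref{lem:spec}, and we put
\[
 c(t)=\int W\psi\,dy,\qquad\kappa(t)=t^{\frac15}d(t)+t^{-\frac1{25}}.
\]
By \eqref{eq:mor},
\begin{equation}\label{eq:kappa}
 \int_t^{2t}\kappa^2\,ds\ls t^{1-\frac2{25}},\qquad\int_T^{T^*}\kappa\,\frac{dt}t\ls T^{-\frac1{25}}.
\end{equation}

\begin{theorem}\label{thm:ad}
Consider an admissible solution and $P\in\{P_*,P_\flat\}$. Assume that there are continuous functions $\lambda>0$ and $y_0$ such that, for $T\le s\le t\le T^*$,
\begin{gather}
 [q(t)-P_{\lambda(t),y_0(t)}]_{\lambda(t)}\le\delta_0,\qquad|y_0(t)|\le t^{0.35},\label{eq:H1}\\
 T^{-\eta}\le T^{\frac13}\lambda(T)\le T^\eta,\qquad
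 \frac12\Big(\frac st\Big)^\eta\le\frac{t^{1/3}\lambda(t)}{s^{1/3}\lambda(s)}\le2\Big(\frac ts\Big)^\eta,\label{eq:H2}\\
 [t^{-\frac12}\Phi]_{\lambda(t)}\le K,\qquad\|a_0\|_{L^\infty}\le K\lambda(T),\qquad m-|c(T)|^2\le T^{-\eta}.\label{eq:H3}
\end{gather}
If $T$ is sufficiently large, then on $[T,T^*]$
\begin{gather}
 m-|c(t)|^2\ls T^{-\eta},\label{eq:C1}\\
 \Big\|\sqrt t\,q(t)-\Phi-\sqrt T\,a_0-\frac m2\int_T^t\psi(s)^2\,\frac{ds}{\sqrt s}\Big\|_{L^\infty(\R)}\ls T^{-\eta/2}\sqrt t\,\lambda(t),\label{eq:C2}\\
 \dot E=\frac{\|\psi'\|_{L^2}^2-E}{2t}+O\Big(\frac{\lambda^2}t\big(T^{-\eta/2}+\kappa\big)\Big).\label{eq:C3}
\end{gather}
\end{theorem}

The proof is completed at the end of the section, after two propositions. Its hypotheses are in force throughout. By \eqref{eq:H2},
\begin{equation}\label{eq:lam}
 t^{-\frac13-\eta}\ls\lambda(t)\ls t^{-\frac13+\eta},\qquad
 \sqrt s\,\lambda(s)\le2(s/t)^{\frac17}\sqrt t\,\lambda(t)\quad(s\le t).
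\end{equation}
By \eqref{eq:decay}, for $s\le t$ the functions $\psi(s)$ and $\psi'(s)$ are smaller than any power of $t^{-1}$ in $|y|\ge t^{3/8}$, both pointwise and in $L^2$. We call such terms negligible.

From \eqref{eq:mult}, \eqref{eq:line} and \eqref{eq:e} we obtain $\|\dot L\|_{H^1_\lambda\to H^{-1}_\lambda}\ls\lambda^{3/2}t^{-1}$. The cutoff terms in $\mathcal F$ are $O(\lambda t^{-3/8})$ in $H^{-1}_\lambda$. Together with \eqref{eq:F} and Lemma \ref{lem:spec} this gives
\begin{equation}\label{eq:small}
 \|\mathcal F\|_{H^{-1}_\lambda}+\lambda^{-2}\|\dot L\|_{H^1_\lambda\to H^{-1}_\lambda}
 +\|\dot\Pi\|_{H^{-1}_\lambda\to H^1_\lambda}+\lambda^2\|\dot R\|_{H^{-1}_\lambda\to H^1_\lambda}\ls\lambda^2\kappa .
\end{equation}
We define
\[
 Y_0=\Pi W=c\psi,\qquad Y_1=RW,\qquad Y_2=R^2W .
\]
Since $\Pi$ and $R$ commute with $L$, these are approximate solutions:
\begin{equation}\label{eq:Y}
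 \|Y_j\|_{H^1_\lambda}\ls\lambda^{-2j},\qquad\|i\dot Y_j-LY_j\|_{H^1_\lambda}\ls\lambda^{2-2j}\kappa\qquad(j=0,1,2).
\end{equation}

\begin{proposition}[Mass of the bound state]\label{prop:mass}
We have $\big||c(t)|^2-|c(T)|^2\big|\ls T^{-\eta}$.
\end{proposition}

\begin{proof}
Perturbation theory gives $\dot\psi=-R\dot L\psi=R(\dot q'\psi)$. Therefore
\[
 \frac d{dt}|c|^2=-2\Re\int\dot q\,(\bar Y_0Y_1)'+O\Big(\Big|\int\mathcal F\psi\Big|\Big).
\]
The cutoff terms in $\mathcal F$ are negligible when paired with $\psi$, so the last term is bounded by the right hand side of \eqref{eq:F} with $\Lambda=\lambda$. We insert \eqref{eq:line}. Since $\|(\bar Y_0Y_1)'\|_{L^1}\ls\lambda^{-1}$, the contribution of $e$ is $O(\kappa/t)$ by \eqref{eq:e}. Thus
\begin{equation}\label{eq:dc}
 \frac d{dt}|c|^2=-\frac1t\Re\Big(\int|W|^2(\bar Y_0Y_1)'+\int q'\bar Y_0Y_1\Big)
 +O\Big(\frac\kappa t+\lambda^{\frac12}t^{-\frac12}d^2+t^{-1-\eta}\Big).
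\end{equation}
We show that both integrals are essentially time derivatives. Define
\[
 \mathcal J_1=\iint_{y_1<y_2}(\bar Y_0W)(y_1)\,(\bar WY_1)(y_2)\,dy_1dy_2,\qquad
 \mathcal J_2=\int q'\bar Y_0Y_2\,dy .
\]
By \eqref{eq:mult} and \eqref{eq:Y}, both are $O(\lambda^{-2})$.

If $i\dot f_j=Lf_j+h_j$ for $j=1,2$, then
\[
 (\bar f_1f_2)^{\displaystyle\cdot}=i(\bar f_1f_2'-\bar f_1'f_2)'+i(\bar h_1f_2-\bar f_1h_2).
\]
We apply this to both factors in $\mathcal J_1$. The flux terms give
\[
 i\int(\bar Y_0W'-\bar Y_0'W)\bar WY_1-\bar Y_0W(\bar WY_1'-\bar W'Y_1)\,dy=-2i\int|W|^2(\bar Y_0Y_1)'\,dy .
\]
The source terms in the equations for $Y_0$ and $Y_1$ contribute $O(\kappa)$, by \eqref{eq:Y} and Cauchy--Schwarz. The source $\mathcal F$ is paired with the functions
\[
 \bar Y_0\int_y^\infty\bar WY_1\qquad\text{and}\qquad\bar Y_1\int_{-\infty}^yY_0\bar W .
\]
These are $O(\lambda^{-2})$ in $H^1_\lambda$, because $\|Y_0WY_1\|_{L^2}\ls\lambda^{-1}$ by \eqref{eq:emb}. Using \eqref{eq:small} we conclude that
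\[
 \dot{\mathcal J}_1=-2i\int|W|^2(\bar Y_0Y_1)'+O(\kappa).
\]
Next, $LY_0=EY_0$ and $LY_2=EY_2+Y_1$. Hence \eqref{eq:mult}, \eqref{eq:small} and \eqref{eq:Y} give
\[
 \dot{\mathcal J}_2=-i\int q'\bar Y_0Y_1+O(\kappa).
\]
Now \eqref{eq:dc} reads
\[
 \frac d{dt}|c|^2=\frac1t\frac d{dt}\Im\Big(\frac12\mathcal J_1+\mathcal J_2\Big)+O\Big(\frac\kappa t+\lambda^{\frac12}t^{-\frac12}d^2+t^{-1-\eta}\Big).
\]
We integrate by parts in time and use $t^{-1}\lambda^{-2}\ls t^{-1/4}$. The error terms integrate to $O(T^{-\eta})$ by \eqref{eq:kappa} and \eqref{eq:mor}.
\end{proof}

This proves \eqref{eq:C1}. Since $\|w-W\|_{L^2}^2\le m-\|W\|_{L^2}^2$ and $\|W-c\psi\|_{L^2}^2=\|W\|_{L^2}^2-|c|^2$, the radiation $z:=w-c\psi$ satisfies
\begin{equation}\label{eq:z}
 \|z\|_{L^2(y>-t)}^2\ls T^{-\eta}.
\end{equation}
We next show that, on average in time, it cannot concentrate below the length scale set by the potential.

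\begin{proposition}[Trace estimate]\label{prop:trace}
Let $T\le t_1\le t_2\le\min\{2t_1,T^*\}$, $|y|\le\sqrt{t_1}$ and $\lambda(t_1)\le\Lambda\ls t_1^{-1/3+\eta}$. Let $J=[y-\Lambda^{-1},y+\Lambda^{-1}]$, and assume that $|a|\ls\Lambda$ on $[t_1,t_2]\times J$. Then
\[
 \int_{t_1}^{t_2}|z(t,y)|^2\,dt\ls T^{-\eta}\Lambda t_1 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:H3}, the oscillation of $p(t)$ on $J$ is $O(\Lambda)$. We also have $\|z\|_{L^\infty(J)}^2+\|z'\|_{L^2(J)}\ls d$. Consider a time interval $I\subset[t_1,t_2]$ of length $\Lambda^{-2}$, fix $t_0\in I$, and put $p_0=p(t_0)$. By \eqref{eq:red},
\[
 i\dot z+z''+p_0'z=\mathcal G:=F-(i\dot Y_0-LY_0)-(p-q)'Y_0+(p_0-p)'z .
\]
The first two terms are $O(\Lambda^2\kappa)$ in $H^{-1}_\Lambda(J)$, by \eqref{eq:F} and \eqref{eq:Y}. The third is negligible. For the last one, \eqref{eq:red} and $|p|\ls t^{-1/4}$ give $\|\dot p\|_{L^2(J)}\ls t^{-1}$. Hence $\|p_0-p\|_{L^2(J)}\ls\Lambda^{-2}t^{-1}$ on $I$. Writing $(p_0-p)'z=((p_0-p)z)'-(p_0-p)z'$, we obtain from \eqref{eq:emb}
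\[
 \|(p_0-p)'z\|_{H^{-1}_\Lambda(J)}\ls\Lambda^{-2}t^{-1}\big(\Lambda d^{\frac12}+\Lambda^{\frac12}d\big)
 \ls\Lambda^2\cdot\Lambda^{-\frac72}t^{-1}d\ls\Lambda^2\kappa .
\]

Let $\vartheta(t)$ be a cutoff supported in $I$, equal to one on its middle half $I'$, with $|\dot\vartheta|\ls\Lambda^2$. We take the Fourier transform in time of the equation for $\vartheta z$ and apply Lemma \ref{lem:ode} at each frequency. By Plancherel's theorem and \eqref{eq:z},
\[
 \int_{I'}|z(t,y)|^2dt\ls\Lambda\int_I\|z\|_{L^2(J)}^2+\Lambda^{-4}\|\mathcal G\|_{H^{-1}_\Lambda(J)}^2\,dt\ls\Lambda\int_I(T^{-\eta}+\kappa^2)\,dt .
\]
We sum over a family of intervals $I$ with bounded overlap and use \eqref{eq:kappa}. This covers $[t_1,t_2]$ up to a set of measure $O(\Lambda^{-2})$. On that set we use $|z|^2\ls d$ and \eqref{eq:mor}, which gives the contribution $O(\Lambda^{-1}t_1^{1/4})=O(t_1^{-\eta}\Lambda t_1)$.
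\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ad}]
It remains to prove \eqref{eq:C2} and \eqref{eq:C3}. In $Z_3$ we define
\[
 \mathcal D(t,y)=\sqrt t\,a-\sqrt T\,a_0-\frac m2\int_T^t\psi(s,y)^2\frac{ds}{\sqrt s},\qquad
 \Lambda(t,y)=\lambda(t)+t^{-\frac13+\eta}\Big(\frac{|y|}{\sqrt t}\Big)^{\frac14}.
\]
The weight has three properties. It is comparable to $\lambda$ for $|y|\le4t^{3/8}$. It changes only by a bounded factor when $t$ is doubled or $y$ is moved by $1/\lambda$. Finally,
\begin{equation}\label{eq:grow}
 \sqrt s\,\Lambda(s,y)\ls(s/t)^{\frac1{24}}\sqrt t\,\Lambda(t,y)\qquad(s\le t).
\end{equation}
We claim that
\begin{equation}\label{eq:D}
 |\mathcal D|\ls T^{-\eta/2}\sqrt t\,\Lambda\quad\text{in }Z_3.
\end{equation}
At $t=T$ this holds, since $\mathcal D=\frac12\sqrt T(g_1-\phi_1)=O(\log T)$. It also holds for $\sqrt t\le|y|\le3\sqrt t$. There $a_0$ vanishes, the integral is negligible, and Lemma \ref{lem:wave} gives $|\mathcal D|\ls t^{1/6}\ls t^{-\eta}\sqrt t\Lambda$.

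By continuity, it suffices to prove \eqref{eq:D} on a time interval on which $|\mathcal D|\le\sqrt t\Lambda$ in $Z_3$. On such an interval $|a|\ls\Lambda$, by \eqref{eq:H3}, \eqref{eq:lam} and $\psi^2\ls\lambda$. Fix $|y|\le\sqrt t$. We know \eqref{eq:D} at the time $\max\{T,y^2\}$, and from then on \eqref{eq:red} gives
\[
 \dot{\mathcal D}=\frac{\varrho-m\psi^2}{2\sqrt t}+O(t^{-\frac34}d\log t),\qquad
 |\varrho-m\psi^2|\ls T^{-\eta}\lambda+\lambda^{\frac12}|z|+|z|^2 .
\]
By Proposition \ref{prop:trace} and \eqref{eq:mor}, the change of $\mathcal D(\cdot,y)$ over any part of a dyadic time interval $[s,2s]$ is
\[
 O\big(T^{-\eta/2}\sqrt s\,\Lambda(s,y)+\log s\big)=O\big(T^{-\eta/2}\sqrt s\,\Lambda(s,y)\big).
\]
Summing with \eqref{eq:grow} proves \eqref{eq:D}. This implies \eqref{eq:C2}, because for $|y|\ge2t^{3/8}$ the function $a_0$ vanishes and the integral is negligible.

Finally, $\dot E=\int\dot q\,(\psi^2)'$, and
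\[
 \int q\,(\psi^2)'=E-\|\psi'\|_{L^2}^2,\qquad\int\psi^2(\psi^2)'=0 .
\]
Moreover $\||W|^2-m\psi^2\|_{L^1}\ls T^{-\eta/2}$, $\|(\psi^2)'\|_{L^\infty}\ls\lambda^2$ and $\|(\psi^2)'\|_{L^1}\ls\lambda$. Thus \eqref{eq:C3} follows from \eqref{eq:line} and \eqref{eq:e}.
\end{proof}

\section{The isospectral flow and the proof of Theorem \ref{main}}\label{sect:proof}

For large $m$, formula \eqref{eq:C2} says that $q$ nearly follows the flow $\partial_\sigma q=2\psi^2$ in the fast time $\sigma=\frac m4\log t$. We first recall the classical explicit solution of this flow.

\begin{lemma}\label{lem:flow}
Let $q_0$ be smooth, and let $\psi_0>0$ be a normalized ground state of $L_{q_0}$ with eigenvalue $-1$. For $\sigma\ge0$ put
\[
 I(\xi)=\int_{-\infty}^\xi\psi_0^2,\qquad\Theta_\sigma=1+(e^\sigma-1)I,\qquad
 \tilde q_\sigma=q_0+2\frac{\Theta_\sigma'}{\Theta_\sigma},\qquad\tilde\psi_\sigma=\frac{e^{\sigma/2}\psi_0}{\Theta_\sigma}.
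\]
Then $\tilde\psi_\sigma$ is the normalized ground state of $L_{\tilde q_\sigma}$, and $\partial_\sigma\tilde q_\sigma=2\tilde\psi_\sigma^2$. The function $\tilde I_\sigma=\int_{-\infty}^\xi\tilde\psi_\sigma^2$ satisfies
\begin{equation}\label{eq:logit}
 \frac{\tilde I_\sigma}{1-\tilde I_\sigma}=e^\sigma\frac I{1-I}.
\end{equation}
\end{lemma}

\begin{proof}
From $\psi_0\Theta_\sigma''=2\psi_0'\Theta_\sigma'$ and $\psi_0''=(1-q_0')\psi_0$ we obtain $\tilde\psi_\sigma''=(1-\tilde q_\sigma')\tilde\psi_\sigma$. A positive eigenfunction is the ground state. Next, $\tilde I_\sigma=e^\sigma I/\Theta_\sigma=\partial_\sigma\log\Theta_\sigma$, which gives the remaining claims.
\end{proof}

Note that $P_*(\xi+\sigma/2)$ is a solution of this flow.

\begin{proof}[Proof of Theorem \ref{main}]
We choose parameters in the following order: a small $\delta>0$ depending on $\eps$, large numbers $\xi_*$ and $B$, a large integer $N$, the mass $M$, and finally $T$. In this proof $C$ and $\gamma$ denote positive absolute constants, which may change from line to line, and the constants in $O(\cdot)$ are absolute. The symbol $o(1)$ denotes a quantity tending to zero as $T\to\infty$, uniformly in $t$. The letter $\mu$ denotes any quantity bounded by $C_N/M+o(1)$.

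\medskip\noindent\emph{The data.}
Let $n^\flat=0$, $P=P_*$ and $P_0=\chi(\cdot/M)P_*$. Then
\[
 [P_0-P_*]_1\le C/M,\qquad0\le P_0(\xi)\le4\min\{1,e^{2\xi}\}.
\]
At time $T$ we take $(g,\phi)=(a_0,-a_0)$, so that $b=0$ and $q=a_0$. We let $w(T)$ be the positive multiple of $\chi(T^{-3/8}y)\psi(T)$ for which $\|u\|_{L^2}^2=M$. This datum is smooth and compactly supported. Its norm in $\mathbf E$ is bounded uniformly in $T$, which fixes $K=K(M)$, and $m-|c(T)|^2$ is negligible.

Let $\mathcal U$ be a ball in $\mathbf H$ around this datum, so small that Definition \ref{def:adm} (1), (2) hold, and that
\[
 |2\pi m-M|\le T^{-1},\qquad m-|c(T)|^2\le T^{-\eta},\qquad\|q(T)-a_0\|_{L^\infty}\le T^{-1}.
\]
We first consider data in $\mathcal U$ with $u,g\omega,\phi\in H^\infty$.

Put $\lambda(t)=\sqrt{-E(t)}$, and let $y_0(t)$ be the median of the probability density $\psi(t)^2$. By Lemma \ref{lem:spec}, at time $T$
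\begin{equation}\label{eq:init}
 |T^{\frac13}\lambda-1|+\lambda|y_0|+[q-P_{\lambda,y_0}]_\lambda\le C/M+o(1).
\end{equation}
Assume that on $[T,T^*]$ the solution is admissible, that \eqref{eq:H1} and \eqref{eq:H2} hold, and that
\begin{equation}\label{eq:boot}
 [q-P_{\lambda,y_0}]_\lambda\le\delta .
\end{equation}
Then Theorem \ref{thm:ad} applies. We shall improve each of these assumptions. Condition (3) of Definition \ref{def:adm} is improved by \eqref{eq:C1}.

\medskip\noindent\emph{Step 1: the width.}
By \eqref{eq:boot} and Lemma \ref{lem:spec}, $\|\psi'\|_{L^2}^2=(\frac13+O(\delta))\lambda^2$. Hence \eqref{eq:C3} and \eqref{eq:kappa} give
\begin{equation}\label{eq:rate}
 \log\frac{\lambda(t)}{\lambda(s)}=-\Big(\frac13+O(\delta)\Big)\log\frac ts+o(1)\qquad(s\le t).
\end{equation}
For small $\delta$ this improves \eqref{eq:H2}.

\medskip\noindent\emph{Step 2: comparison with the isospectral flow.}
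Write $\sigma(s,t)=\frac m4\log(t/s)$. Fix $t_1\in[T,T^*]$ and put $\lambda_1=\lambda(t_1)$. For $\sigma=\sigma(t_1,t)\in[0,N]$ define
\[
 q_\sigma(\xi)=\lambda_1^{-1}q\big(t,y_0(t_1)+\xi/\lambda_1\big).
\]
Let $\psi_\sigma$ be the ground state of $L_{q_\sigma}$, and let $\xi_\sigma=\lambda_1(y_0(t)-y_0(t_1))$ be the median of $\psi_\sigma^2$. In this range $t/t_1=1+O(\mu)$ and $\lambda(t)/\lambda_1=1+O(\mu)$. In particular $q_\sigma$ is within $C\delta$ of a translate of $P_*$ in $[\,\cdot\,]_1$. Subtracting \eqref{eq:C2} at the times $t$ and $t_1$ gives
\[
 \Big[q_\sigma-q_0-2\int_0^\sigma\psi_{\sigma'}^2\,d\sigma'\Big]_1\le\mu .
\]
Let $\tilde q_\sigma$ be the exact solution from Lemma \ref{lem:flow} with the same initial value $q_0$. As long as $[q_\sigma-\tilde q_\sigma]_1\le\delta_0/2$, Lemma \ref{lem:spec} yields $\|\psi_\sigma-\tilde\psi_\sigma\|_{H^1}\le C[q_\sigma-\tilde q_\sigma]_1$. Gronwall's inequality and continuity therefore give
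\begin{equation}\label{eq:compare}
 [q_\sigma-\tilde q_\sigma]_1+\|\psi_\sigma-\tilde\psi_\sigma\|_{H^1}\le\mu,\qquad
 \frac{I(\xi_\sigma)}{1-I(\xi_\sigma)}=e^{-\sigma}(1+O(\mu)),
\end{equation}
where the second statement follows from the first and \eqref{eq:logit}.

By \eqref{eq:boot} we have $I(\xi)=e^{2\xi}/(1+e^{2\xi})+O(\delta)$. Hence
\[
 \xi_\sigma=-\sigma/2+O(\delta+\mu)\qquad(0\le\sigma\le1).
\]
We divide a time interval $[s,t]$ into steps of unit length in $\sigma$, with one shorter step at the beginning, and add up these displacements. By \eqref{eq:H2} we have $\lambda(s')\le2(s/s')^{1/4}\lambda(s)$ for $s\le s'$, and $\lambda(s')\sim\lambda(t)$ if $\sigma(s',t)\le m$. We obtain
\begin{align}
 \lambda(s)\big(y_0(s)-y_0(t)\big)&\ge\gamma\,\sigma(s,t)-C,\label{eq:move1}\\
 \lambda(t)\big(y_0(s)-y_0(t)\big)&\ge\gamma\min\{\sigma(s,t),m\}-C,\label{eq:move2}
\end{align}
as well as
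\begin{equation}\label{eq:move3}
 |y_0(t)|\le Cm/\lambda(t),\qquad\xi_N\le-N/3 .
\end{equation}
In particular the bound for $y_0$ in \eqref{eq:H1} is improved.

\medskip\noindent\emph{Step 3: the two sides of the ring.}
Put $G=\sqrt t\,q$ and $\mathcal A(t)=\sqrt t\,\lambda(t)$. By \eqref{eq:C2},
\begin{equation}\label{eq:G}
 G(t,y)=\sqrt T\,a_0(y)+2\int_T^t\sqrt s\,\psi(s,y)^2\,d\sigma(s)+o(1)\mathcal A(t),\qquad d\sigma(s)=\frac m4\frac{ds}s .
\end{equation}
Let $\xi\ge0$. If $y\le y_0(t)-\xi/\lambda(t)$, then \eqref{eq:move1} gives $\lambda(s)(y_0(s)-y)\ge\gamma\sigma(s,t)+\xi/2-C$ for all $s\le t$. By \eqref{eq:decay}, \eqref{eq:lam} and the bound for $P_0$,
\begin{equation}\label{eq:ahead}
 |G(t,y)|\le\big(Ce^{-\gamma\xi}+o(1)\big)\mathcal A(t).
\end{equation}
If instead $y\ge y_0(t)+\xi/\lambda(t)$, let $s=s(t,y,\xi)$ be the smallest time in $[T,t]$ such that $\lambda(y-y_0)\ge\xi$ on $[s,t]$. Then
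\begin{equation}\label{eq:s}
 s=T\qquad\text{or}\qquad\lambda(s)(y-y_0(s))=\xi .
\end{equation}
For $s'\in[s,t]$ and $y'\ge y$, we have $y'\ge y_0(s)$, and so \eqref{eq:move2} gives
\[
 \lambda(s')(y'-y_0(s'))\ge\max\big\{\xi,\ \gamma\min\{\sigma(s,s'),m\}-C\big\}.
\]
By \eqref{eq:lam}, $\int_T^t\mathcal A\,d\sigma\le Cm\mathcal A(t)$, and $me^{-\gamma m}\le C$. Thus \eqref{eq:G} and \eqref{eq:decay} imply
\begin{equation}\label{eq:behind}
 |G(t,y')-G(s,y')|\le\big(Ce^{-\gamma\xi}+o(1)\big)\mathcal A(t)\qquad(y'\ge y).
\end{equation}
Taking $\xi=0$ in \eqref{eq:ahead}--\eqref{eq:behind}, we find in particular
\begin{equation}\label{eq:sup}
 \|G(t)\|_{L^\infty}\le C\mathcal A(t).
\end{equation}

\medskip\noindent\emph{Step 4: the well regains its shape.}
Let $\nu=Ce^{-\gamma N}+o(1)$, with suitable constants. We claim that for all $t\in[T,T^*]$
\begin{equation}\label{eq:core}
 [q-P_{\lambda,y_0}]_\lambda\le C\nu+\mu\quad\text{on the half-line }\lambda(y-y_0)\le N/13,
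\end{equation}
meaning that the supremum defining the seminorm is restricted to this half-line.

If $\sigma(T,t)\le N$, take $t_1=T$ in Step 2. By \eqref{eq:init} we may run the Gronwall argument with the solution $P_*(\xi+\sigma/2)$ in place of $\tilde q_\sigma$. This gives \eqref{eq:core} on the whole line.

Otherwise choose $t_1$ with $\sigma(t_1,t)=N$, and consider the half-line $\xi\le-N/4$. There $|q_0|\le\nu$ by \eqref{eq:ahead}, and $I\le\nu$ by \eqref{eq:decay}. The function $k=\psi_0'/\psi_0+q_0$ solves
\[
 k'=1-(k-q_0)^2 .
\]
If $k>1+\nu$ at some point of the half-line, then $k$ blows up at a finite distance to the left of it. If $k<1-\nu$ at some point, then $k\le-\frac12$ near $-\infty$, and $\psi_0$ is unbounded. Both are impossible. Hence $\psi_0'/\psi_0=1+O(\nu)$, and therefore $I'/I=2+O(\nu)$.

Put $\Xi=(e^N-1)I$. By \eqref{eq:move3} the point $\xi_N$ lies on the half-line, and \eqref{eq:compare} gives $\Xi(\xi_N)=1+O(\nu+\mu)$. It follows that
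\[
 \log\Xi(\xi)=(2+O(\nu))(\xi-\xi_N)+O(\nu+\mu).
\]
Since $P_*(\xi)=4e^{2\xi}/(1+e^{2\xi})$, we obtain, uniformly for $\xi\le-N/4$,
\[
 \tilde q_N=q_0+\frac{2\Xi'}{1+\Xi}=\frac{4\Xi}{1+\Xi}+O(\nu)=P_*(\xi-\xi_N)+O(\nu+\mu).
\]
This region contains $\xi\le\xi_N+N/12$. Together with \eqref{eq:compare}, this proves \eqref{eq:core}.

\medskip\noindent\emph{Step 5: the wake is flat.}
We require $N\ge13(\xi_*+B+1)$. Let $y\ge y_0(t)+\xi_*/\lambda(t)$, $J=[y,y+1/\lambda(t)]$ and $s=s(t,y,\xi_*)$.

If $t/s\ge B$, then \eqref{eq:sup} and \eqref{eq:lam} give $|G(s)|\le CB^{-1/7}\mathcal A(t)$. If $t/s\le B$, then $|J|\le B/\lambda(s)$. According to the alternative \eqref{eq:s}, we apply \eqref{eq:init} or \eqref{eq:core} at time $s$. As $P_*$ has oscillation at most $4e^{-2\xi_*}$ on $[\xi_*,\infty)$, the oscillation of $G(s)$ on $J$ is at most $C(e^{-2\xi_*}+B(\nu+\mu))\mathcal A(s)$.

In either case \eqref{eq:behind} shows that the oscillation of $q(t)$ on $J$ is at most
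\[
 C\big(e^{-\gamma\xi_*}+B^{-\frac17}+B(\nu+\mu)\big)\lambda(t),
\]
and the same bound holds for $P_{\lambda,y_0}$. All other intervals of length $1/\lambda(t)$ are covered by \eqref{eq:core}. Choosing $\xi_*$ and $B$, then $N$, then $M$, and then $T$ large, we obtain \eqref{eq:boot} with $\delta/2$ in place of $\delta$.

\medskip\noindent\emph{Conclusion.}
All assumptions have been improved. By continuity, \eqref{eq:energy} and the local theory, the solution exists for all $t\ge T$, is bounded in $\mathbf E$, and satisfies the above estimates. By \eqref{eq:boot} and Lemma \ref{lem:spec},
\[
 \big\|\psi-\lambda^{\frac12}\psi_*(\lambda(\cdot-y_0))\big\|_{L^2}\le C\delta .
\]
On the support of $W$ we have $b=o(1)$ and $r/t=1+o(1)$. Thus \eqref{eq:z} and \eqref{eq:C1} give \eqref{eq:ring}, with $r_0=t+y_0$ and error $(C\delta+o(1))\sqrt M$. The bounds for $\lambda$ and $r_0$ follow from \eqref{eq:rate} and \eqref{eq:move3}, and \eqref{eq:trapped} follows from \eqref{eq:C1}, \eqref{eq:z} and \eqref{eq:decay}.

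All of these estimates are uniform over the smooth data considered, which are dense in $\mathcal U$. By continuous dependence they extend to every datum in $\mathcal U$; at each fixed time one takes a convergent subsequence of the parameters. Translating the initial time from $T$ to $0$ completes the proof.
\end{proof}

\section{Counterexamples to scattering}\label{sect:counter}

\begin{proof}[Proof of Theorem \ref{thm:small}]
For a small $A>0$ consider the radial free wave
\[
 n^\flat(t,x)=-A\int_0^\infty J_0(kr)\cos\Big(kt-\frac\pi4\Big)k^{\frac12-\alpha}e^{-k}\,dk .
\]
Its Fourier transform is a constant multiple of $A\cos(kt-\frac\pi4)k^{-1/2-\alpha}e^{-k}$, where $k=|\xi|$. Since $\alpha<\frac12$, the pair $(n^\flat,v^\flat)$ belongs to $H^\infty$ and has $L^2$ norm $O(A)$. We insert
\[
 J_0(z)=\Big(\frac2{\pi z}\Big)^{\frac12}\cos\Big(z-\frac\pi4\Big)+O\big(z^{-\frac12}(1+z)^{-1}\big)
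\]
and use $\int_0^\infty e^{iky}k^{-\alpha}e^{-k}dk=\Gamma(1-\alpha)(1-iy)^{\alpha-1}$. In $Z_6$ this gives
\[
 n^\flat=-A\,\Gamma(1-\alpha)(2\pi t)^{-\frac12}\Re(1-iy)^{\alpha-1}+O(t^{\alpha-\frac32}).
\]
As $\alpha-\frac32=-1-\eta$, condition \eqref{eq:tail} holds with
\[
 \Phi(y)=-A_1\Im(1-iy)^\alpha=A_2P_\flat(y)+O(1)
\]
for some constants $A_1,A_2>0$. We put $P=P_\flat$, $P_0=0$, $y_0=0$ and
\[
 \lambda(t)=\big(A_2t^{-\frac12}\big)^{\frac1{1+\alpha}} .
\]
Then $\lambda$ is a constant multiple of $t^{-1/(3-2\eta)}$, so \eqref{eq:H2} holds for large $T$. Moreover,
\[
 t^{-\frac12}\Phi=P_{\lambda,0}+O(t^{-\frac12}),\qquad t^{-\frac12}=o(\lambda).
\]

Fix a small $m>0$. At time $T$ let $g=\phi=0$, and let $w(T)$ be the positive multiple of $\chi(T^{-3/8}y)\psi(T)$ with $\int\varrho\,dy=m$. The datum is smooth, and its norm in $\mathbf E$ is $O(A+\sqrt m)$. Condition \eqref{eq:H3} holds for it, and also for all sufficiently small smooth perturbations in $\mathbf H$.

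As long as the solution is admissible and \eqref{eq:H1} holds, the estimates \eqref{eq:C2}, \eqref{eq:decay} and \eqref{eq:lam} give
\[
 [q-P_{\lambda,0}]_\lambda\le Cm+o(1)\qquad(T\to\infty)
\]
with an absolute constant $C$. If $Cm\le\delta_0/4$ and $T$ is large, this improves \eqref{eq:H1}, while \eqref{eq:C1} improves condition (3) of Definition \ref{def:adm}. Hence these bounds hold for all $t\ge T$. For large $T$ we obtain \eqref{eq:trapped} from \eqref{eq:C1}, \eqref{eq:z} and \eqref{eq:decay}. We conclude by density and a translation in time, as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $h_k$ be the restriction of $u(t_k)$ to the annulus $\Omega_k=\{||x|-t_k|\le t_k^{2/5}\}$. We claim that for every $\varphi\in L^2$ and all $\ell_k>0$, $x_k\in\R^2$,
\[
 \int|h_k(x)|\,\ell_k^{-1}\big|\varphi((x-x_k)/\ell_k)\big|\,dx\to0 .
\]
By density we may assume that $\varphi$ is bounded and compactly supported. The integral is then taken over a disc $D_k$ of radius $O(\ell_k)$. If $\ell_k\ge\sqrt{t_k}$, then $|\Omega_k\cap D_k|\ls t_k^{2/5}\ell_k$, and the integral is $O(t_k^{-1/20})$. If $\ell_k\le\sqrt{t_k}$, radial symmetry gives $\|h_k\|_{L^2(D_k)}^2\ls\ell_k/t_k$, and the integral is $O(t_k^{-1/4})$. This proves the claim.

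Pairing $u(t_k)-\sum_jf_{j,k}$ with $h_k$ now shows that its $L^2$ norm is at least $\|h_k\|_{L^2}-o(1)$. The corollary follows from \eqref{eq:trapped}.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:spec} and \ref{lem:ode}}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
By scaling and translation let $\lambda=1$ and $y_0=0$. The potential $-P'$ is negative, locally integrable, and tends to zero at infinity. Hence $L_P$ has essential spectrum $[0,\infty)$ and a simple negative lowest eigenvalue. By \eqref{eq:mult}, $L_q-L_P$ has norm $O(\delta_0)$ from $H^1$ to $H^{-1}$. By the min-max principle, $L_q$ has an isolated simple lowest eigenvalue close to that of $L_P$, and its eigenfunction can be chosen positive.

On a fixed small circle around this eigenvalue, $(L_q-\zeta)^{-1}:H^{-1}\to H^1$ is given by a convergent Neumann series. The operators $\Pi$ and $R$ are, up to constant factors, the contour integrals of $(L_q-\zeta)^{-1}$ and $(\zeta-E)^{-1}(L_q-\zeta)^{-1}$. This gives the boundedness and the smooth Lipschitz dependence.

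For the decay we use the Combes--Thomas argument \cite{CT}. Let $\theta=\min\{|y|,j\}$ with $j\ge1$. Conjugation with $e^{\gamma\theta}$ changes $L_q$ by an operator of norm $O(\gamma)$ from $H^1$ to $H^{-1}$. For small $\gamma$ the contour integral therefore shows that $e^{\gamma\theta}\Pi e^{-\gamma\theta}:L^2\to H^1$ is bounded uniformly in $j$. Its norm equals $\|e^{\gamma\theta}\psi\|_{H^1}\|e^{-\gamma\theta}\psi\|_{L^2}$, and the second factor is bounded below. Thus $\|e^{\gamma|y|}\psi\|_{H^1}\ls1$. Finally, on a unit interval around $y_1$, the function $\psi'+(q-q(y_1))\psi$ has the derivative $-E\psi+(q-q(y_1))\psi'$. This yields the pointwise bound for $\psi'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
After rescaling and subtracting a constant from $q$, we may assume that $J=[-1,1]$, $y=0$ and $|q|\le K$. Write $f=f_0+f_1'$, and put
\[
 \mathcal N=\|h\|_{L^2}+\|f_0\|_{L^2}+\|f_1\|_{L^2},\qquad k=h'+qh-f_1 .
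\]
We must show $|h(0)|\ls\mathcal N$. The equation becomes
\[
 h'=k-qh+f_1,\qquad k'=-\tau h+f_0+q(k-qh+f_1).
\]
Let $\zeta=\chi(2\,\cdot)$. The identity $\int(\zeta^2\bar hk)'=0$ gives
\[
 \|\zeta k\|_{L^2}^2\le\tau\|\zeta h\|_{L^2}^2+C\mathcal N\|\zeta k\|_{L^2}+C\mathcal N^2,
\]
so that $\|\zeta k\|_{L^2}^2\ls\max\{\tau,1\}\mathcal N^2$. If $\tau\le1$, then $\|h\|_{H^1(-1/2,1/2)}\ls\mathcal N$, and we are done. If $\tau>1$, put $\mathcal E=|h|^2+\tau^{-1}|k|^2$. Then $\int_{-1/2}^{1/2}\mathcal E\ls\mathcal N^2$. In $\mathcal E'$ the leading terms $\pm2\Re(\bar hk)$ cancel, so that $|\mathcal E'|\ls\mathcal E+|f_0|^2+|f_1|^2$. Hence $\mathcal E(0)\ls\mathcal N^2$.
\end{proof}

\end{document}
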